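\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\syn}{syn}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\sg}{\sigma^{\mathrm g}}

\title{A threshold theorem for adiabatic quantum computation in a heat bath}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Self-correcting quantum memories store information at positive temperature without active error correction. We prove that a slowly changing local Hamiltonian can \emph{compute} under the same conditions. For every quantum circuit we give a path of bounded, finite-range Hamiltonians on a seven-dimensional lattice, starting from decoupled qubits, that carries out the circuit inside its ground space. Below a constant temperature and a constant strength of arbitrary, slowly varying local control errors, the computation succeeds with polynomial overhead in time and polylogarithmic overhead in space. Only the bath removes entropy, and the only measurement is the final one. The proof combines a gapless adiabatic theorem for metastable states with a positive polymer expansion of the perturbed Gibbs state.
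\end{abstract}

\section{Introduction and main result}

An adiabatic quantum computer is operated by changing its Hamiltonian slowly \cite{FGGS,ADK}. Part of its appeal is the hope that an energy gap and a cold environment can replace active error correction. It has remained open whether there is a \emph{threshold theorem} of this kind, in which the temperature, the control errors and the interaction strengths are all independent of the size of the computation. Energy penalties suppress thermal errors \cite{JFS}, but the known guarantees need a penalty that grows logarithmically with the size \cite{L19}. Young, Sarovar and Blume-Kohout \cite{YSB} found that the natural ways of correcting errors in an encoded problem Hamiltonian need terms of high weight. In the \emph{holonomic} form of the model \cite{ZR}, the computation takes place inside a degenerate ground space. There, fault tolerance is known with active error correction \cite{OBL}, and universal schemes with a constant gap have been built from codes that are not thermally stable \cite{CLB}.

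Two difficulties appear at fixed temperature. The system contains a positive density of excitations, so it is far from its ground space and the closed-system adiabatic theorem says nothing. The usual open-system adiabatic theorem \cite{DS} does not help either. It follows the Gibbs state, in which the logical information has been lost. One has to follow a metastable state instead, and show that the driving does not stretch thermal excitations into logical errors.

For a Hamiltonian that does not change, much is known. The four-dimensional toric code is a self-correcting memory \cite{DKLP,AHHH}, and it equilibrates quickly within a logical sector \cite{BGL}. Very recently, Morris and Malz \cite{MM}, and concurrent works discussed there, proved that self-correction survives weak perturbations. Bomb\'in, Chhajlany, Horodecki and Martin-Delgado \cite{BCHM} found self-correcting codes with a universal set of local operations in seven dimensions, and proposed a way to initialize them. Their operations are gates and measurements applied from outside. Autonomous computation has also been achieved with engineered, non-thermal dissipation \cite{DST}. Balasubramanian, Davydova and Lin \cite{BDL}, who constructed a self-correcting memory in three dimensions, ask for a passive quantum computer there. They name passive initialization, and non-Clifford gates by code switching in contact with the bath, as unsolved problems. To our knowledge, a complete passive computation in a heat bath has not been proved possible in any dimension. We prove it in dimension seven.

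\subsection{Main result}

Let $\mathsf C$ be a circuit on a line of $n$ qubits with input $|0\dots0\rangle$ and $n'\ge n$ gates $X$, Hadamard, SWAP and CCZ on neighbouring qubits. These gates are universal \cite{Shi}. Let $p_{\mathsf C}$ be the output distribution in the computational basis. Given $L\in\mathbb N$, we put one qubit on each site of
\[
\Lambda=\big([-1,2L+2]^6\times[1,n]\big)\cap\mathbb Z^7,\qquad N=|\Lambda|=n(2L+4)^6 .
\]
Distances are taken in the maximum norm. In Section~\ref{sec:schedule} we construct an explicit \emph{schedule}
\[
H(\tau)=\sum_{x\in\Lambda}h_x(\tau),\qquad 0\le\tau\le M,\qquad M\le C_0\,n'L,
\]
where $C_0$ is an absolute constant. At each $\tau$ the terms commute. Their norms, ranges and Lipschitz constants are at most $C_0$, and $H(0)=\sum_x(1-Z_x)/2$. The gap above the ground space is at least $1/C_0$, except on $n$ unit intervals. At the end of each of these the ground state degeneracy doubles, which creates one logical qubit.

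The device realizes the schedule imperfectly. Its Hamiltonian is
\begin{equation}\label{eq:G}
G(\tau)=H(\tau)+\sum_{x\in\Lambda}v_x(\tau),\qquad \|v_x(\tau)\|\le\varepsilon,
\end{equation}
where $v_x(\tau)$ is any self-adjoint operator that is supported within distance $r$ of $x$ and is $1$-Lipschitz in $\tau$. We run the schedule at speed $\eta\in(0,1]$ in contact with a bath at inverse temperature $\beta$. The initial state $\rho(0)$ is the Gibbs state of $G(0)$, and for $0\le t\le M/\eta$,
\begin{equation}\label{eq:master}
\dot\rho=\cL_t\rho=-i[G(\eta t)+H_{\rm LS}(t),\rho]+\int\Big(J_{t,j}\,\rho\,J_{t,j}^\dagger-\tfrac12\{J_{t,j}^\dagger J_{t,j},\rho\}\Big)\,dj .
\end{equation}
Here $H_{\rm LS}(t)$ is self-adjoint, $j$ runs over a measure space, and $\cL_t$ is measurable in $t$. We assume the following, for some $\kappa\ge1$ and all $t$.
\begin{itemize}
\item[(B1)] \emph{Locality.} $\cL_t=\sum_x\cL_{t,x}$ with $\|\cL_{t,x}\|_\diamond\le\kappa$. For each $\varrho\ge1$, the map $\cL_{t,x}$ is within diamond distance $\kappa e^{-\varrho/\beta^2}$ of a linear map that acts only on the qubits within distance $\varrho$ of $x$.
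\item[(B2)] \emph{Thermality.} $\cL_t\,e^{-\beta G(\eta t)}=0$.
\item[(B3)] \emph{Coupling to every qubit.} For each $\zeta\in(0,1]$, every single-qubit Pauli operator is within norm distance $\zeta$ of an operator $\int c(j)J_{t,j}\,dj$ with $\|c\|_{L^2}\le\kappa\zeta^{-\kappa}$.
\end{itemize}
At time $M/\eta$ we measure $Z$ on every qubit. A classical polynomial-time decoder, which knows nothing about the $v_x$ or the bath, turns the outcome into $n$ bits. Let $p_{\rm out}$ be their distribution.

\begin{theorem}[Threshold theorem]\label{thm:main}
For every $r$ there is $\beta_0$, and for every $\beta\ge\beta_0$ there is $\varepsilon_0>0$, such that the following holds. For every $\kappa$ there are $C_*,c_*,a>0$ such that for all circuits $\mathsf C$, all $L$ and $\eta$, all control errors \eqref{eq:G} with $\varepsilon\le\varepsilon_0$, and all baths satisfying \textup{(B1)--(B3)},
\begin{equation}\label{eq:main}
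\|p_{\rm out}-p_{\mathsf C}\|_1\le C_*\,MN^4\big(\eta^{a}+\eta^{-1}e^{-c_*L}\big).
\end{equation}
\end{theorem}

With $L=\lceil(1+a)c_*^{-1}\log(2/\eta)\rceil$, the right side is $O((n')^{5}\eta^{a/2})$. Error $\delta$ is therefore reached in time polynomial in $n'/\delta$, with $O(n\log^6(n'/\delta))$ qubits. The thresholds $\beta_0$ and $\varepsilon_0$ do not depend on $\eta$. The schedule can be run as slowly as one likes, at a polylogarithmic cost in space, although the bath then acts many times on every qubit during every gate.

\begin{rmk}[Examples of baths]
For $\varepsilon=0$, consider the Davies generator of $H(\eta t)$ with all single-qubit Pauli couplings and a positive continuous rate function. Its jump operators are local, and each Pauli operator is the sum of boundedly many Bohr components. So it satisfies (B1)--(B3). For $\varepsilon>0$ one can take the generator of \cite{CKG} with Metropolis weight and filter width $1/\beta$. By Lieb--Robinson bounds its locality length is $O(\beta)$. A Pauli operator $P$ is a multiple of the integral of its filtered Fourier components. These decay exponentially in the frequency, because $e^{itG}Pe^{-itG}$ is bounded and analytic in a strip, while the weight decays at most exponentially. Truncating the integral gives (B3).
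\end{rmk}

\begin{rmk}[Scope]
The theorem concerns the holonomic form of adiabatic computation and Markovian baths. It does not treat linear interpolations with a unique ground state, and it leaves the three-dimensional question of \cite{BDL} open. The control errors vary on the time scale of the schedule. Our proof gives $\varepsilon_0=e^{-O(\beta)}$, whereas the memory threshold of \cite{MM} is uniform in $\beta$.
\end{rmk}

\subsection{About the proof}

Each logical qubit is a toric code on a box, and we change the dimension of the box between four and six, one layer at a time. The Hadamard gate is transversal, and in six dimensions CCZ has bounded depth \cite{KYP}. This is an adiabatic code deformation as in \cite{CLB}, and a version of the dimensional jump of \cite{B16} without measurements. Initialization needs care, because a stray field would reverse a ferromagnet that held the input. We therefore create each logical qubit along a line, the only place where local perturbations can see its value.

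The dynamical input is an abstract adiabatic theorem, Theorem~\ref{thm:adiabatic}. It replaces the gap of the Lindbladian by two properties of a family of states:
\begin{itemize}
\item \emph{almost stationarity}, which says that the bath hardly changes the state;
\item a \emph{transport inequality}, which says that the bath can produce the change required by the driving.
\end{itemize}
It is an analogue of the action estimates for annealed Langevin dynamics \cite{GTC}. The use of the Dirichlet form to control local commutators appears in \cite{CR}.

To verify the two properties, we write the perturbed Gibbs state as a \emph{positive} mixture of locally modified code states, in the spirit of \cite{BLMT}. Almost stationarity then follows from the bottleneck argument of \cite{AHHH,CLBT}, in a form close to that of \cite{MM}. The main work is the transport inequality with a polynomial constant. It uses the exchange of a cluster between two independent copies of the system, a classical device \cite{vdB} with a quantum version in \cite{AHLW}. The locality input throughout is the local indistinguishability of code states \cite{BHM}. Local indistinguishability of Gibbs states has a similar role in the low-temperature adiabatic theory of closed systems \cite{HLW}.

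\section{Mathematical setup}

Constants $c,C,c_i,C_i$ depend only on $r$. Starred constants may also depend on $\beta$ and $\kappa$. We always take $\beta$ large in terms of $r$. We may assume that $L$ is large and that $N\le e^L$, since \eqref{eq:main} is trivial otherwise.

\subsection{Blocks and layouts}

The $j$th \emph{block} is the slice $x_7=j$ of $\Lambda$. Consider in it a box $Q=\prod_{i=1}^6[a_i,2\ell_i]$ of integer points, called \emph{cells}. Declare each direction \emph{absolute} or \emph{relative}, and put
\[
\deg x=\#\{i\text{ absolute}:x_i\text{ odd}\}-\#\{i\text{ relative}:x_i\text{ odd}\}.
\]
Let $\delta x$ be the sum, over $\mathbb F_2$, of the cells $x\pm e_i\in Q$ of degree $\deg x+1$. This is a tensor product of complexes, one for each direction. For $a_i=0$ the factor has one-dimensional cohomology, in degree $0$. For $a_i=-1$ it is acyclic. The type of a direction with interval $\{0\}$ is irrelevant. We use three kinds of \emph{shapes}.
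\begin{itemize}
\item A \emph{code box} has all $a_i=0$ and $\ell_i\le L+1$, and $\ell_i\ge L$ in at least two absolute and two relative directions. The \emph{standard box} is $[0,2L]^4\times\{0\}^2$, with directions $1,2$ absolute and $3,4$ relative.
\item The \emph{pinned boxes} are the empty set and $\mathsf P_\ell=[-1,2\ell]\times[0,2L]^3\times\{0\}^2$ for $0\le\ell\le L$, with the types of the standard box.
\item A \emph{pierced box} is $\mathsf P_L$ without the \emph{hole} $\{-1\}\times[0,2L]\times[0,2\ell_3]\times[0,2\ell_4]\times\{0\}^2$, where $0\le\ell_3,\ell_4\le L$ and $|\ell_3-\ell_4|\le1$. Its \emph{seam} is the line $\{-1\}\times[0,2L]\times\{0\}^4$.
\end{itemize}
The hole is a subcomplex of the acyclic complex $\mathsf P_L$, with one-dimensional cohomology in degree $1$. So a pierced box, like a code box, has one-dimensional cohomology in degree $0$ and none elsewhere.

Each cell of degree $1$ carries a \emph{check}, the product of $Z$ over the adjacent cells of degree $0$ in the shape. Each cell of degree $-1$ carries the corresponding product of $X$. Every site of the block that is not a cell of degree $0$ is \emph{idle} and carries the check $Z$. The checks commute. Pinned boxes encode no qubit. The other shapes encode one, and its logical operator $\bar X$ is the product of $X$ over the cells whose absolute coordinates are even and whose relative coordinates vanish. Exchanging the two types, and $X$ with $Z$, gives $\bar Z$.

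A \emph{layout} assigns a shape to each block, with at most one pierced box. If there is one, we split the code space into the eigenspaces $\cC_\pm$ of its $\bar Z$. Otherwise $\cC_+$ is the code space and $\cC_-=0$. The \emph{syndrome} $\syn P$ of a Pauli operator $P$ is the set of checks that anticommute with it. Syndromes are added modulo $2$. In geometric statements we identify a check with its site, which carries at most two checks.

\subsection{The schedule}\label{sec:schedule}

A family $(k_x)_{x\in\Lambda}$ is \emph{admissible} for a layout if the following holds. Each $k_x$ is a function of the checks within distance $C_0$ of $x$, takes values in $[0,C_0]$, and vanishes when these checks are satisfied. Moreover, $\sum_xk_x\ge|s|/C_0$ on every syndrome $s$. Admissible families form a convex set. The \emph{standard} family counts the violated checks at each site.

\begin{lem}[Moves]\label{lem:moves}
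For each of the following operations there are a circuit $U$ of bounded depth and range and a family $(k_x)$, admissible for the old layout, such that $(Uk_xU^\dagger)$ is admissible for the new layout.
\begin{itemize}
\item[(i)] Replacing $\emptyset$ by $\mathsf P_0$ or $\mathsf P_\ell$ by $\mathsf P_{\ell+1}$, and changing one $\ell_i$ by one, between two code boxes or two pierced boxes. Here $U$ acts as the logical identity.
\item[(ii)] The logical $X$ or Hadamard gate on a code box, where the latter exchanges the types of all directions, and the logical SWAP of two adjacent standard boxes.
\item[(iii)] The logical CCZ gate on three adjacent code boxes, of which the $j$th has relative directions $2j-1,2j$ with $\ell_i=L$ and four absolute directions with $\ell_i=L+1$.
\end{itemize}
\end{lem}

The proof is in Appendix~\ref{app:moves}. The schedule consists of \emph{steps} of unit length, and a move takes three of them. We interpolate linearly from the standard family to $(k_x)$. We then conjugate by a path $U(\tau)$ from $1$ to $U$, which runs through the layers of the circuit in turn. Finally we interpolate linearly to the new standard family.

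At the start all blocks are empty, and we load them one after another. A block is first grown to $\mathsf P_L$. The checks of $\mathsf P_L$ are those of the pierced box with $\ell_3=\ell_4=0$, together with $L+1$ further $Z$-type checks on the seam, which we call \emph{pins}. In the next step, the \emph{release}, we turn the pins off linearly. The layout of this step is by definition the pierced one. In it the pins have trivial syndrome and equal $1$ on $\cC_+$. We then increase $\ell_3$ and $\ell_4$ alternately up to $L$. This leaves the standard box with $\bar Z=1$, which from then on is regarded as a code box.

Next we apply the gates of $\mathsf C$. A four-dimensional code box can trade one of its directions for an unused one, by growing the latter with the same type and then shrinking the former. So $O(L)$ moves prepare the shapes needed for a gate, and $O(L)$ moves restore the standard box afterwards. This completes the schedule, which has the properties stated in the introduction.

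On each step we have a layout and a unit vector $\psi\in\cC_+$, the ideal logical state. We work in the \emph{code frame}, that is, we conjugate everything by $U(\tau)^\dagger$, which is $1$ on most steps. In this frame
\[
G=K+V,\qquad K=\sum_xk_x,\qquad V=\sum_xv_x,\qquad U^\dagger\partial_\tau U=\sum_xu_x .
\]
The family $(k_x)$ is admissible, apart from the additional non-negative pin terms during a release. After enlarging $r$, we may assume that $r\ge2$, that $k_x,v_x,u_x$ are supported within distance $r$ of $x$, and that conjugation by $U(\tau)^{\pm1}$ enlarges supports by at most $r$.

\subsection{Local indistinguishability and fillings}

Put $R=20r$. A set is \emph{connected} if it is connected by steps of length at most $R$, and its components in this sense are its \emph{pieces}. At most $C^u$ connected sets of size $u$ contain a given site. Each piece of a syndrome is a syndrome, because it is closed and there is no cohomology in degrees $\pm1$. The next lemma is proved in Appendix~\ref{app:fill}.

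\begin{lem}\label{lem:geometry}
There is $C_1\ge5$ such that every layout has the following properties.
\begin{itemize}
\item[\textup{(LI)}] Let $P$ be a Pauli operator with trivial syndrome, supported in a set $T$ with $\diam T\le L$. Then $P$ is a scalar on $\cC_+$ and on $\cC_-$. Up to a phase, it is a product of checks within distance $C_1(1+\diam T)$ of $T$, unless a seam passes within that distance of $T$.
\item[\textup{(F)}] Let $\gamma$ be a connected syndrome with $\diam\gamma\le L$. There are at most $C_1|\gamma|^2$ single-qubit Pauli operators $P_1,P_2,\dots$ within distance $C_1(1+\diam\gamma)$ of $\gamma$ whose product $E_\gamma$ has syndrome $\gamma$. For each $j$, some connected set of size at most $C_1|\gamma|$ contains $\gamma$, $\syn(P_j\cdots P_1)$ and the site of $P_j$.
\end{itemize}
The operator $E_\gamma$ can be computed in polynomial time. It is of $X$-type if $\gamma$ consists of $Z$-type checks.
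\end{lem}

If $\diam\gamma>L$, let $E_\gamma$ be any Pauli operator with syndrome $\gamma$ supported in the blocks that $\gamma$ meets. It too lies within distance $C_1(1+\diam\gamma)$ of $\gamma$. For a syndrome $s$, let $E_s$ be the product of $E_\gamma$ over its pieces, and put $|s\rangle=E_s\psi$. This is an eigenvector of $K$, and we write $K(s)$ for the eigenvalue.

Fix $d=c_0L$ so that $d+2C_1(1+d)\le L$. A set is \emph{sparse} if its components with respect to steps of length $2R$ have diameter at most $d-2$. A Pauli operator is sparse if its support is.

\begin{lem}\label{lem:sparse}
Let $P$ be a sparse Pauli operator with syndrome $s$. Then the pieces of $s$ have diameter at most $d$, and on each of $\cC_\pm$ the operator $P$ equals $E_s$ up to a phase.
\end{lem}

\begin{proof}
Factor $P=\prod_iP_i$ over the components. The syndromes $s_i$ of the factors have diameter at most $d$ and mutual distance more than $R$. Hence $E_s=\pm\prod_iE_{s_i}$. Each $E_{s_i}^\dagger P_i$ has trivial syndrome and diameter at most $L$, so it is a scalar on $\cC_\pm$ by (LI).
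\end{proof}

\section{An adiabatic theorem for metastable states}

In this section $\cL_t$, $0\le t\le1/\eta$, is any bounded family of Lindbladians of the form \eqref{eq:master}. For self-adjoint $f$, put
\begin{equation}\label{eq:carre}
\Gamma_t(f)=\cL_t^\dagger(f^2)-\cL_t^\dagger(f)f-f\cL_t^\dagger(f)=\int[J_{t,j},f]^\dagger[J_{t,j},f]\,dj .
\end{equation}
Let $\sigma(\tau)$, $0\le\tau\le1$, be a Lipschitz family of states, and set $\cD_t(f)=\tr\sigma(\eta t)\Gamma_t(f)$. We make two assumptions, for almost all $t$, with parameters $\lambda\ge0$, $b\ge1$ and $a\in(0,1]$.

\medskip\noindent\textbf{(AS) Almost stationarity.} We have $\|\cL_t\sigma(\eta t)\|_1\le\lambda$.

\medskip\noindent\textbf{(TR) Transport inequality.} We have $\|\sigma'(\eta t)\|_1\le b$, and all self-adjoint $f$ with $\|f\|\le1$ satisfy
\[
|\tr\sigma'(\eta t)f|\le b\big(\cD_t(f)^a+\lambda\big).
\]

Assumption (TR) says that an observable which almost commutes with all jumps hardly notices the driving. Such an observable need not be close to a constant. In our application it can be any logical observable.

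\begin{theorem}\label{thm:adiabatic}
Under \textup{(AS)} and \textup{(TR)}, every state evolving by $\dot\rho=\cL_t\rho$ satisfies
\[
\|\rho(1/\eta)-\sigma(1)\|_1\le\|\rho(0)-\sigma(0)\|_1+3b^2\eta^a+2b\lambda/\eta .
\]
\end{theorem}

\begin{proof}
We may assume $\lambda\le\eta$. Let $f(t)$ solve $\dot f=-\cL_t^\dagger f$ with an arbitrary self-adjoint final value of norm at most $1$. Then $\|f(t)\|\le1$, and $\tr\rho(t)f(t)$ is constant. By \eqref{eq:carre},
\[
\frac{d}{dt}\tr\sigma f=\tr(\eta\sigma'-\cL_t\sigma)f,\qquad
\frac{d}{dt}\tr\sigma f^2=\tr(\eta\sigma'-\cL_t\sigma)f^2+\cD_t(f).
\]
Since $0\le\tr\sigma f^2\le1$, the second identity gives $\int\cD_t(f)\,dt\le1+b+\lambda/\eta\le3b$. By the first identity, (TR) and Jensen's inequality, the total change of $\tr\sigma f$ is at most $b\big((3b\eta)^a+\lambda\big)+\lambda/\eta$. Now take the supremum over the final value.
\end{proof}

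\section{Proof of Theorem~\ref{thm:main} via encoded thermal states}

\begin{theorem}[Encoded thermal states]\label{thm:states}
In the setting of Theorem~\ref{thm:main}, each step has a Lipschitz family of states $\sigma(\tau)$ with the following properties, where $\lambda=C_*Ne^{-c_*L}$.
\begin{itemize}
\item[(i)] Assumption \textup{(AS)} holds.
\item[(ii)] The first state is within trace distance $\lambda$ of $\rho(0)$. The two states at the common endpoint of consecutive steps are within $\lambda$ of each other.
\item[(iii)] Measuring and decoding the last state gives a distribution within $\lambda$ of $p_{\mathsf C}$.
\item[(iv)] Assumption \textup{(TR)} holds with $b=C_*N^2$ and some $a=a(r,\beta,\kappa)>0$.
\end{itemize}
\end{theorem}

Parts (i)--(iii) are proved in Section~\ref{sec:states}, and part (iv) in Section~\ref{sec:transport}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
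Apply Theorem~\ref{thm:adiabatic} to each of the $M$ steps and add the errors from (ii) and (iii). Each step contributes at most $C_*N^4(\eta^a+\eta^{-1}e^{-c_*L})$.
\end{proof}

\section{Construction of the states: Proof of Theorem~\ref{thm:states}(i)--(iii)}\label{sec:states}

\subsection{A positive expansion}

\begin{prop}\label{prop:positive}
There is $C_2\ge1$ such that, with $q=e^{-(10C_2+2)\beta}$ and for $\varepsilon\le\varepsilon_0(r,\beta)$,
\begin{equation}\label{eq:positive}
e^{-\beta G}=(1+q)^{-N}\sum_{\omega\subset\Lambda}q^{|\omega|}\,O_\omega\,e^{-\beta K}O_\omega^\dagger,\qquad O_\omega=\prod_{Y\text{ piece of }\omega}O_Y .
\end{equation}
The operator $O_Y$ is supported within distance $5r$ of $Y$, and
\[
\|O_Y^{\pm1}\|\le e^{C_2\beta|Y|},\qquad\|\partial_\tau O_Y\|\le C_*e^{C_2\beta|Y|}.
\]
\end{prop}

\begin{proof}
Expand $\Theta=e^{\beta K/2}e^{-\beta G}e^{\beta K/2}$ in its Dyson series in the operators $e^{tK}v_xe^{-tK}$, $|t|\le\beta/2$. The terms of $K$ commute, so these operators are supported within distance $3r$ of $x$ and have norm at most $\varepsilon e^{C\beta}$. Let $\Theta_T$ be the sum of the terms whose set of labels $x$ is exactly $T$. It is self-adjoint, by inclusion--exclusion over subsets of $T$. It factorizes over the pieces of $T$, and $\|\Theta_T\|\le(\exp(\beta\varepsilon e^{C\beta})-1)^{|T|}$. Put $p=q/(1+q)$, and choose $\varepsilon_0$ so that this bound is at most $(\theta p)^{|T|}$, for a small $\theta=\theta(r)$. Define
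\[
W(\omega)=\sum_{T\subset\omega}p^{-|T|}\Theta_T .
\]
Then $W(\omega)$ factorizes over the pieces of $\omega$. Its average over a Bernoulli$(p)$ random set $\omega$ is $\Theta$.

We claim that $W(\omega)>0$ and $\frac12W(\omega\setminus x)\le W(\omega)\le2W(\omega\setminus x)$ for $x\in\omega$. We argue by induction on $|\omega|$. With $T^R$ the $R$-neighbourhood of $T$,
\[
W(\omega)-W(\omega\setminus x)=\sum_{T\subset\omega\text{ connected},\ x\in T}p^{-|T|}\Theta_T\,W(\omega\setminus T^R).
\]
The two factors of each summand commute. By induction, $0\le W(\omega\setminus T^R)\le2^{C|T|}W(\omega\setminus x)$. So the sum lies between $\pm\sum_{u\ge1}(C\theta)^uW(\omega\setminus x)$, which proves the claim for small $\theta$.

In particular $2^{-|Y|}\le W(Y)\le2^{|Y|}$. Put $O_Y=e^{-\beta K/2}W(Y)^{1/2}e^{\beta K/2}$, which gives \eqref{eq:positive}. Only $C|Y|$ terms of $K$ take part in the conjugation. This gives the support and the norm bounds, with $C_2$ independent of $q$. Termwise differentiation gives $\|\partial_\tau W(Y)\|\le C_*|Y|2^{|Y|}$. The last bound follows, since $\|\partial_\tau W(Y)^{1/2}\|\le2^{|Y|/2}\|\partial_\tau W(Y)\|$.
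\end{proof}

A \emph{configuration} is a pair $\xi=(s,\omega)$ of a syndrome and a subset of $\Lambda$. Its pieces are those of $s$ and those of $\omega$. It is \emph{small} if they all have diameter at most $d$. Let $\varphi_\xi$ be the unit vector in the direction of $O_\omega|s\rangle$, and put
\[
w(\xi)=e^{-\beta K(s)}q^{|\omega|}\,\|O_\omega|s\rangle\|^2 .
\]
Let $\nu=w/\Xi$ be the resulting probability measure on small configurations. The \emph{encoded thermal state}, in the code frame, is
\[
\sigma=\sum_{\xi\text{ small}}\nu(\xi)\,|\varphi_\xi\rangle\langle\varphi_\xi| .
\]
By (LI), it does not depend on the choice of the fillings $E_\gamma$ in (F).

\subsection{Islands}

Suppose the pieces of $\omega$ have diameter at most $d$. Then
\begin{equation}\label{eq:nY}
\|O_\omega|s\rangle\|^2=\prod_Yn_Y(s),\qquad n_Y(s)=\langle s|O_Y^\dagger O_Y|s\rangle\in\big[e^{-2C_2\beta|Y|},e^{2C_2\beta|Y|}\big].
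\end{equation}
Indeed, expand each $O_Y^\dagger O_Y$ in Pauli operators. A product of these has zero expectation unless every factor has trivial syndrome, and in that case $|s\rangle$ is an eigenvector of every factor by (LI). The same argument shows that $n_Y(s)$ does not depend on $\psi\in\cC_+$.

The number $n_Y(s)$ can depend on pieces of $s$ that do not touch $Y$. To describe this, fix a large constant $A\ge R$. For a connected set $\alpha$, put $\alpha^+=\alpha$ unless a seam passes within distance $A|\alpha|$ of $\alpha$. In that case, add to $\alpha$ a shortest path to the seam and all points of the seam within distance $3A|\alpha|$ of the end of this path. Then $\alpha^+$ is connected, has size at most $C|\alpha|$, and lies within distance $4A|\alpha|$ of $\alpha$. It contains every point of the seam within distance $A|\alpha|$ of $\alpha$. We call $\alpha$ and $\alpha'$ \emph{linked} if
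\[
\dist(\alpha^+,\alpha'^{+})\le A\min(|\alpha|,|\alpha'|).
\]

\begin{lem}\label{lem:link}
Let $Y$ and $\alpha$ be connected sets that are not linked, with $\diam Y\le d$. Let $P$ be a Pauli operator with trivial syndrome, supported within distance $5r$ of $Y$. Let $P'$ be a Pauli operator with $\syn P'\subset\alpha$, supported within distance $C_1(1+\diam\alpha)$ of $\alpha$. Then $P$ and $P'$ commute.
\end{lem}

\begin{proof}
Suppose they anticommute. Then their supports meet, so $\dist(Y,\alpha)\le C|\alpha|$, with $C$ independent of $A$. For large $A$ this is a contradiction if $|\alpha|\le|Y|$. Otherwise apply (LI) to $P$. If $P$ is a product of checks within distance $C|Y|$ of $Y$, then one of them lies in $\alpha$. If not, a point of the seam lies within distance $C|Y|$ of $Y$. This point is within distance $A|\alpha|$ of $\alpha$, so it belongs to $\alpha^+$. In both cases the two sets are linked.
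\end{proof}

The \emph{islands} of a configuration are the components of the link graph on its pieces. The size $|I|$ of an island is the total size of its pieces. By Lemma~\ref{lem:link}, $n_Y(s)$ depends only on the island of $Y$. The energy $K(s)$ is additive over islands. For the admissible terms this follows from their range. For a pin at $x$ it holds because $x\in\gamma^+$ for every piece $\gamma$ whose filling anticommutes with the pin. Therefore
\begin{equation}\label{eq:islands}
w(\xi)=\prod_{I\text{ island of }\xi}w(I),\qquad w(I)\le e^{-c\beta|I|}.
\end{equation}
A family of pieces of total size $u$ with a connected link graph lies in a connected set of size at most $Cu$. To see this, root a spanning tree and join each $\alpha^+$ to the extension of its parent by a path of length at most $A|\alpha|$. In particular, at most $C^u$ such families contain a given site.

The \emph{halo} of an island $I$ is a ball in $\mathbb Z^7$ of radius $C|I|$ around one of its points. We choose $C$ so that it contains the $r$-neighbourhoods of the pieces of $I$ and of the supports of their operators $E_\gamma$ and $O_Y$. A configuration is \emph{good} if the components of the union of its halos, with respect to steps of length $2R$, have diameter at most $d/10$. A good configuration is small. Moreover,
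\begin{equation}\label{eq:goodsparse}
\text{the halos of a good configuration and any one ball of radius $d/10$ form a sparse set.}
\end{equation}

We also need an auxiliary measure $\nu_0=w_0/\Xi_0$. The weight $w_0$ is $w$ with the pin terms left out of $K(s)$. The measure lives on all configurations whose pieces of $\omega$ have diameter at most $d$, with no restriction on $s$. For a set $T$, let $\mathsf n_T(\xi)$ be the total size of the pieces $Y$ of $\omega$ with $\dist(Y,T)\le5A|Y|$.

\begin{lem}\label{lem:peierls}
The following holds for both $\nu$ and $\nu_0$. A given family of islands of total size $u$ occurs with probability at most $e^{-c\beta u}$. Moreover, for every set $T$,
\begin{equation}\label{eq:peierls}
\mathbb P(\xi\text{ is not good})\le e^{-c\beta L},\qquad
\mathbb E\,e^{8C_2\beta\,\mathsf n_T}\le\exp\big(e^{-\beta}|T|\big).
\end{equation}
\end{lem}

\begin{proof}
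Removing the given islands is injective, so the first claim follows from \eqref{eq:islands}.

If $\xi$ is not good, it contains a chain of distinct islands of total size $u\ge cL$ whose consecutive halos are within distance $2R$. The chain lies in a connected set of size at most $Cu$, so there are at most $NC^u$ possibilities for it. Summing $NC^ue^{-c\beta u}$ and using $N\le e^L$ gives the first bound in \eqref{eq:peierls}.

By \eqref{eq:nY}, given pieces $Y_i$ of $\omega$ occur with probability at most $\prod_i(qe^{2C_2\beta})^{|Y_i|}$. Hence the expectation is at most $\prod_Y\big(1+(qe^{10C_2\beta})^{|Y|}\big)$, over all connected $Y$ with $\dist(Y,T)\le5A|Y|$. This is at most $\exp\big(|T|\sum_{u\ge1}C^ue^{-2\beta u}\big)$.
\end{proof}

\subsection{Comparison with the Gibbs state}

For an operator $\phi$ on $\cC_+$, put
\[
\sg[\phi]=\Xi^{-1}\sum_{\xi\text{ good}}e^{-\beta K(s)}q^{|\omega|}\,O_\omega E_s\,\phi\,E_s^\dagger O_\omega^\dagger .
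\]
Then $\|\sigma-\sg[|\psi\rangle\langle\psi|]\|_1\le e^{-c\beta L}$. Let $\phi_0$ be the maximally mixed state on $\cC_+$, and let $\rho_G$ be the Gibbs state of $G$.

\begin{lem}\label{lem:gibbs}
With $\mu=e^{-c\beta}$, we have
\[
\rho_G=z\,\sg[\phi_0]+\rho_-+\rho_{\rm bad},\qquad z\ge\tfrac18e^{-2\mu L},\qquad\|\rho_{\rm bad}\|_1\le Ce^{-c\beta L}.
\]
The positive operator $\rho_-$ is supported on the span of the spaces $O_\omega E_s\,\cC_-$ with $(s,\omega)$ good.
\end{lem}

\begin{proof}
In \eqref{eq:positive}, decompose $e^{-\beta K}$ over the spaces $E_s\cC_\pm$, on which $K$ is a scalar. All the resulting terms are positive. Those with good $(s,\omega)$ give $z\,\sg[\phi_0]+\rho_-$, and the rest give $\rho_{\rm bad}$. Adding a piece $Y$ to $\omega$ multiplies the trace of a term by at most $(qe^{2C_2\beta})^{|Y|}$. So the terms with a piece of $\omega$ of diameter more than $d$ carry a fraction at most $e^{-c\beta L}$ of the trace.

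Up to a common factor, the other terms have traces $w_+(\xi)=w(\xi)$ and $w_-(\xi)$, where $w_-$ is defined with a vector of $\cC_-$ in place of $\psi$. By (LI), $n_Y(s)$ is the same for both signs unless $Y$ is within distance $5A|Y|$ of the seam. The pin terms are non-negative. Hence
\[
w_\pm(\xi)\le w_0(\xi)\exp\big(4C_2\beta\,\mathsf n_{\rm seam}(\xi)\big),
\]
where $\mathsf n_{\rm seam}=0$ if there is no seam. By \eqref{eq:peierls} and the Cauchy--Schwarz inequality, $w_++w_-$ has total mass at most $2\Xi_0e^{\mu L}$. Its mass on configurations that are not good is at most $2\Xi_0e^{\mu L-c\beta L}$.

A pin is violated in $|s\rangle$ only if some island $I$ lies within distance $C|I|$ of it. This has $\nu_0$-probability at most $e^{-c\beta}$. Jensen's inequality, for $\nu_0$ conditioned on good configurations, now gives $\sum_{\rm good}w\ge\frac12\Xi_0e^{-\mu L}$. Together these bounds prove the lemma.
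\end{proof}

\subsection{Proof of (i)--(iii)}

Let $\mathcal V$ be the isometry $e_s\otimes\chi\mapsto E_s\chi$, where $\chi\in\cC_+$ and the orthonormal vectors $e_s$ are labelled by the syndromes whose pieces have diameter at most $d$. Put $\Pi=\mathcal V\mathcal V^\dagger$. Lemma~\ref{lem:sparse} has two consequences.
\begin{itemize}
\item[(a)] Suppose $\phi\mapsto\mathcal S[\phi]$ is a linear combination of maps $P\phi P'$ with sparse Pauli operators $P,P'$. Then $\mathcal S[\phi]=\mathcal V(\varsigma\otimes\phi)\mathcal V^\dagger$ with $\varsigma$ independent of $\phi$. In particular, $\|\mathcal S[\phi]\|_1$ is the same for all states $\phi$ on $\cC_+$.
\item[(b)] $\Pi P\,\cC_-=0$ for every sparse Pauli operator $P$.
\end{itemize}

\emph{Proof of (i).} Let $\cL'$ be the sum of the approximants in (B1) with $\varrho=d/10-r$. By \eqref{eq:goodsparse}, statement (a) applies to $\cL'\sg[\phi]$, and (b) gives $\Pi(\cL'\rho_-)\Pi=0$. By Lemma~\ref{lem:gibbs} and (B2),
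\[
\|\cL'\sg[|\psi\rangle\langle\psi|]\|_1=\|\Pi(\cL'\sg[\phi_0])\Pi\|_1
\le z^{-1}\big(\|(\cL'-\cL_t)\rho_G\|_1+\|\cL'\rho_{\rm bad}\|_1\big)
\le C_*Ne^{2\mu L-cL/\beta^2}.
\]
For large $\beta$ we have $4\mu\le c/\beta^2$. Replacing $\cL'$ by $\cL_t$ and $\sg[|\psi\rangle\langle\psi|]$ by $\sigma$ costs at most $C_*Ne^{-c_*L}$.

\emph{Proof of (ii).} In the first layout $\dim\cC_+=1$ and $\cC_-=0$, so the first claim follows from Lemma~\ref{lem:gibbs}.

The state does not jump when the layout stays the same, or when a pierced box with $\ell_3=\ell_4=L$ is renamed a code box. The remaining cases are the end of a conjugation by a circuit $U$ and the start of a release, for which we put $U=1$. Mark the objects of the new layout by a prime. Then $U\rho_GU^\dagger=\rho_{G'}$, $U\cC_+=\cC_+'$, $U\cC_-\subset\cC_-'$ and $U\psi=\psi'$. For good $(s,\omega)$, the operator $UO_\omega E_sU^\dagger$ is supported in the halos, so it is a combination of sparse Pauli operators. By (a), the trace norm of $U\sg[\phi]U^\dagger-(\sg)'[U\phi U^\dagger]$ is the same for all states $\phi$. Take $\phi=\phi_0$. By (b) and Lemma~\ref{lem:gibbs} for the two layouts, both $z\,U\sg[\phi_0]U^\dagger$ and $z'(\sg)'[\phi_0']$ are within $Ce^{-c\beta L}$ of $\Pi'\rho_{G'}\Pi'$. The operators $\sg[\phi_0]$ and $(\sg)'[\phi_0']$ have trace $1-O(e^{-c\beta L})$. So the trace norm in question is at most $Cz^{-1}e^{-c\beta L}$.

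\emph{Proof of (iii).} The decoder reads off the set $s_Z$ of violated $Z$-type checks from the measured bits. If its pieces have diameter at most $d$, it flips the bits in the support of $E_{s_Z}$. It then outputs the parities $\bar Z_1,\dots,\bar Z_n$. This procedure measures commuting diagonal observables $\hat Z_j$. Applying Lemma~\ref{lem:sparse} to the $X$-part of a sparse Pauli operator $P$ gives $\hat Z_jP=P\bar Z_j$ on $\cC_+$. For good $(s,\omega)$, the same relation therefore holds for $O_\omega E_s$, which is a multiple of an isometry on $\cC_+$. So the outcome in $\varphi_\xi$ has distribution exactly $p_{\mathsf C}$. \qed

\section{The transport inequality: Proof of Theorem~\ref{thm:states}(iv)}\label{sec:transport}

Fix a time and a self-adjoint $f$ with $\|f\|\le1$, and express $f$ and $\Gamma=\Gamma_t(f)$ in the code frame. Write $\cD=\cD_t(f)$. We use two parameters, $\zeta\in(0,1]$ and an integer $1\le m\le c_1L$, which are chosen at the end. For a unit vector $u$ put
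\[
g(u)=\kappa\zeta^{-\kappa}\|\Gamma^{1/2}u\|+2\zeta .
\]
By (B3) and the Cauchy--Schwarz inequality, $\|[P,f]u\|\le g(u)$ for every single-qubit Pauli operator $P$ of the original frame. It follows that every $B$ supported in a set $T$ satisfies
\begin{equation}\label{eq:comm}
\|[B,f]u\|\le C^{|T|}\,\|B\|\max_{P'}g(P'u),
\end{equation}
where $P'$ runs over the Pauli operators of the code frame supported within distance $2r$ of $T$. To see this, expand $B$ in Pauli operators of the original frame and apply the Leibniz rule. Then expand the factor to the right of each commutator in Pauli operators of the code frame.

Put $F(\xi)=\langle\varphi_\xi,f\varphi_\xi\rangle$ and $g(\xi)=g(\varphi_\xi)$. Since $\sigma$ is a mixture of the $\varphi_\xi$,
\begin{equation}\label{eq:gbar}
\sum_\xi\nu(\xi)g(\xi)\le\bar g:=\kappa\zeta^{-\kappa}\cD^{1/2}+2\zeta .
\end{equation}

\subsection{Typical configurations}

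A \emph{patch} is a connected set $T$ with $|T^+|\le C_3m$. The constant $C_3$ is chosen so large that the connected sets of size $O(m)$ arising in Section~\ref{sec:derivative} are patches. The implied constants there do not depend on $C_3$ or $\beta$. We then choose $c_1$ so small that the $C_1(1+\diam T)$-neighbourhood of a patch $T$ lies in a ball of radius $d/10$, and that $R(C_3+1)m\le d$.

A \emph{neighbour} of $\xi$ is a configuration that differs from $\xi$ only inside one patch. We call $\xi$ \emph{typical} if it is good and $\mathsf n_T(\xi)\le m$ for all connected $T$ with $|T|\le C_3m$. By \eqref{eq:peierls}, Markov's inequality and a union bound,
\begin{equation}\label{eq:typical}
\nu(\xi\text{ is not typical})\le Ne^{-c\beta m}.
\end{equation}
Let $g^*(\xi)$ be the maximum of $g$ over the neighbours of $\xi$.

\begin{lem}\label{lem:neighbours}
Let $\xi=(s,\omega)$ be typical and let $\xi'=(s',\omega')$ be a neighbour. Then $\xi'$ is small. If a Pauli operator $P$ has syndrome $s+s'$ and is supported in a ball of radius $d/10$, then $P|s\rangle=|s'\rangle$ up to a phase. Moreover,
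\[
\sum_{\xi\text{ typical}}\nu(\xi)\,g^*(\xi)\le Ne^{C\beta m}\,\bar g .
\]
\end{lem}

\begin{proof}
The claim about $P$ follows from \eqref{eq:goodsparse} and Lemma~\ref{lem:sparse}. It applies to $P=E_{s+s'}$, which also shows that the pieces of $s'$ have diameter at most $d$.

Let $T$ be the patch, and use Lemma~\ref{lem:link} with $\alpha=T$ and $P'=E_{s+s'}$. Each $k_x$ is a combination of Pauli operators with trivial syndrome. So its value changes only if $\{x\}$ is linked to $T$, and $|K(s')-K(s)|\le Cm$. A piece $Y$ of $\omega$ that is not linked to $T$ is also a piece of $\omega'$, and $n_Y(s')=n_Y(s)$. The remaining pieces have total size at most $\mathsf n_{T^+}(\xi)\le m$ in $\omega$, and at most $m+|T|$ in $\omega'$. Thus $\xi'$ is small, and $w(\xi)\le e^{C\beta m}w(\xi')$.

There are at most $NC^m$ possible differences between $\xi$ and $\xi'$. For each of them the map $\xi\mapsto\xi'$ is injective. Summing over the differences and using \eqref{eq:gbar} gives the last claim.
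\end{proof}

The next lemma says that $f$ is almost a scalar on the local modifications of a vector $\varphi_{\xi_0}$.

\begin{lem}\label{lem:scalar}
Let $\xi$ be typical, let $\xi_0=(s_0,\omega_0)$ be a configuration, and let $T$ be a set with $\dist(T,\omega_0)>R$. Suppose one patch contains both the $R$-neighbourhood of $T$ and the difference of $\xi$ and $\xi_0$. Then, with $\varphi=\varphi_{\xi_0}$, all $B,B'$ supported within distance $5r$ of $T$ satisfy
\[
\big|\langle B\varphi,fB'\varphi\rangle-\langle B\varphi,B'\varphi\rangle F(\xi_0)\big|\le C^m\,\|B\|\,\|B'\|\,g^*(\xi).
\]
\end{lem}

\begin{proof}
A Pauli operator $P'$ supported within distance $8r$ of $T$ commutes with $O_{\omega_0}$. By Lemma~\ref{lem:neighbours}, $P'\varphi$ is, up to a phase, the vector of the neighbour $(s_0+\syn P',\omega_0)$. So \eqref{eq:comm} gives $\|[B'',f]\varphi\|\le C^m\|B''\|g^*(\xi)$ for all $B''$ supported within distance $6r$ of $T$.

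We may therefore replace $\langle B\varphi,fB'\varphi\rangle$ by $\langle\varphi,B^\dagger B'f\varphi\rangle$. Expand $B^\dagger B'$ in at most $C^m$ Pauli operators $P$. If $P$ has trivial syndrome, then $\varphi$ is an eigenvector of $P$ by (LI), and $\langle\varphi,Pf\varphi\rangle=\langle\varphi,P\varphi\rangle F(\xi_0)$. Otherwise $P$ anticommutes with a check $S$. This check commutes with $O_{\omega_0}$, so $S\varphi=\pm\varphi$. Then $\langle\varphi,P\varphi\rangle=0$, and
\[
2|\langle\varphi,Pf\varphi\rangle|=|\langle\varphi,P[S,f]\varphi\rangle|\le C^mg^*(\xi).\qedhere
\]
\end{proof}

We will take $B$ and $B'$ to contain a product $O$ of operators $O_Y$, over pieces of total size at most $m$. Since $\|O\|\,\|O^{-1}\|\le e^{2C_2\beta m}$, normalizing the resulting vectors costs only a factor $e^{C\beta m}$.

\subsection{The derivative of the state}\label{sec:derivative}

Within a step, the vectors $|s\rangle$ and the set of small configurations do not depend on $\tau$. Assign each piece $Y$ of $\omega$ to its lexicographically first site. Put
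\[
B_x=u_x+(\partial_\tau O_Y)O_Y^{-1},\qquad a_x(\xi)=-\beta\,\partial_\tau k_x(s)+\partial_\tau\log n_Y(s),
\]
where the second summands are present only if a piece $Y$ is assigned to $x$. Both $\|B_x\|$ and $|a_x|$ are at most $C_*e^{2C_2\beta|Y|}$. By \eqref{eq:peierls}, their second moments under $\nu$ are at most $C_*$. Differentiating the frame, the vectors and the weights, we find that the state in the original frame satisfies
\begin{equation}\label{eq:derivative}
\tr\sigma'f=\sum_x\mathbb E_\nu\,2\operatorname{Re}\Big(\langle\varphi_\xi,fB_x\varphi_\xi\rangle-\langle\varphi_\xi,B_x\varphi_\xi\rangle F(\xi)\Big)+\sum_x\operatorname{Cov}_\nu(a_x,F).
\end{equation}
In particular $\|\sigma'\|_1\le C_*N$. We show that each summand is at most
\begin{equation}\label{eq:summand}
C_*N\big(e^{C\beta m}\bar g+e^{-c\beta m}\big).
\end{equation}

\emph{The first sum.} Configurations that are not typical are handled by \eqref{eq:typical} and the Cauchy--Schwarz inequality. For typical $\xi$, let $T$ consist of $x$ and the pieces of $\omega$ within distance $R$ of $x$. These pieces have total size at most $m$. Let $\xi_0$ be $\xi$ without them. By Lemma~\ref{lem:scalar}, $\langle\varphi_\xi,fB_x\varphi_\xi\rangle$ equals $\langle\varphi_\xi,B_x\varphi_\xi\rangle F(\xi_0)$, and $F(\xi)$ equals $F(\xi_0)$, up to errors $C_*e^{C\beta m}g^*(\xi)$. Now Lemma~\ref{lem:neighbours} gives \eqref{eq:summand}.

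\emph{The covariances.} Let $\xi,\xi'$ be independent with law $\nu$. Form the link graph on the pieces of both configurations and the additional set $\{x\}$. Let $\mathcal X$ be the family of pieces in the component of $\{x\}$. In each configuration it is a union of islands. Exchanging the two parts of $\mathcal X$ produces a new pair $(\tilde\xi,\tilde\xi')$ of small configurations. This map is an involution, and it preserves $\nu\otimes\nu$ by \eqref{eq:islands}. By Lemma~\ref{lem:link}, it exchanges $a_x(\xi)$ and $a_x(\xi')$. Hence
\[
\operatorname{Cov}_\nu(a_x,F)=\tfrac12\,\mathbb E\Big[\big(a_x(\xi)-a_x(\xi')\big)\big(F(\xi)-F(\tilde\xi)\big)\Big].
\]
By Lemma~\ref{lem:peierls} and the count after \eqref{eq:islands}, the total size of $\mathcal X$ exceeds $m$ with probability at most $e^{-c\beta m}$. This event and atypical $\xi$ are again handled by the Cauchy--Schwarz inequality. In the remaining case $|a_x(\xi)-a_x(\xi')|\le C_*e^{C\beta m}$, and it suffices to prove
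\begin{equation}\label{eq:path}
|F(\xi)-F(\tilde\xi)|\le e^{C\beta m}g^*(\xi).
\end{equation}

We go from $\xi=(s,\omega)$ to $\tilde\xi=(\tilde s,\tilde\omega)$ in three stages. First we remove the pieces of $\omega$ that belong to $\mathcal X$, which leaves a set $\omega_1$. Next we change $s$ into $\tilde s$ by applying the sequences in (F) for the syndrome pieces in $\mathcal X$, one piece after another. This takes at most $C_1m^2$ single-qubit Pauli operators. Finally we add the pieces of $\omega'$ that belong to $\mathcal X$.

In the first and last stages, Lemma~\ref{lem:scalar} applies with $\xi_0=(s,\omega_1)$ and $\xi_0=(\tilde s,\omega_1)$, and with $T$ the union of the pieces concerned. In the middle stage, consider one operator $P$ at a site $y$, which takes $s_1$ to $s_2$. Let $T$ consist of $y$ and the pieces of $\omega_1$ within distance $R$ of $y$. They have total size at most $m$, because $\xi$ is typical. Let $O$ be the product of their operators, and let $\xi_0$ be $(s_1,\omega_1)$ without them. The vectors of $(s_1,\omega_1)$ and $(s_2,\omega_1)$ are multiples of $O\varphi_{\xi_0}$ and $OP\varphi_{\xi_0}$. By Lemma~\ref{lem:scalar}, both values of $F$ are within $e^{C\beta m}g^*(\xi)$ of $F(\xi_0)$.

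It remains to check the patch condition of that lemma. The family $\mathcal X$ lies in a connected set of size $O(m)$. By (F), the syndrome of the unfinished sequence and the site $y$ lie in a second such set, which meets the first. The pieces near $y$ add at most $m$ sites. The $R$-neighbourhood of the union is the required patch. Adding the errors proves \eqref{eq:path}, and hence \eqref{eq:summand}.

\subsection{Choice of the parameters}

Choose $\zeta=e^{-(C+1)\beta m}$, with $C$ from \eqref{eq:summand}. By \eqref{eq:gbar} and \eqref{eq:derivative},
\[
|\tr\sigma'f|\le C_*N^2\big(e^{C_*m}\cD^{1/2}+e^{-c\beta m}\big)\qquad\text{for all }1\le m\le c_1L .
\]
Let $m$ be the integer part of $\min\{(4C_*)^{-1}\log(1/\cD),\,c_1L\}$. If $m\ge1$, the right side is at most $C_*N^2(\cD^a+e^{-c_*L})$ for some $a=a(r,\beta,\kappa)>0$. If $m<1$, then $\cD$ is bounded below, and the same bound follows from $\|\sigma'\|_1\le C_*N$. This proves (TR). \qed

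\appendix

\section{The moves: Proof of Lemma~\ref{lem:moves}}\label{app:moves}

\emph{(i)} Let $Q\subset Q'$ be the two shapes. It suffices to go from $Q$ to $Q'$, since we may invert the circuit. Growth of a code box in a relative direction reduces to growth in an absolute direction by exchanging $X$ and $Z$. In all remaining cases $Q'\setminus Q=T\cup T'$ consists of two adjacent layers, related by a unit translation $t\mapsto t'$. We have $\delta t=t'+\delta_Tt$ and $\delta t'=(\delta_Tt)'$, where $\delta_Tt$ is a sum of cells of $T$. For growth in an absolute direction, $T$ is the even layer. For a hole, it is the odd layer.

Apply a Hadamard gate to each qubit of degree $0$ in $T'$. For each $t\in T$ of degree $0$, the cell $t'$ carries a $Z$-check of $Q'$ in which $t$ is the only qubit from $T$. Apply a CNOT onto $t$ from every other qubit of this check. These CNOTs commute, and they complete the circuit $U$. Conjugation by $U$ has the following effects.
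\begin{itemize}
\item The idle checks of the new qubits become the $Z$-checks of $Q'$ in $T'$ and its $X$-checks in $T$.
\item The $Z$-checks of $Q$ are unchanged. They are also checks of $Q'$, since $\delta$ maps $T\cup T'$ into itself.
\end{itemize}
By $\delta^2=0$, a $Z$-check at $t\in T$ is the product of the other $Z$-checks adjacent to $t'$. Likewise, an $X$-check at $t'\in T'$ is the product of the $X$-checks at $\delta_Tt$. So the conjugate of an $X$-check of $Q$ commutes with all $Z$-checks of $Q'$. It differs from the check of $Q'$ at the same cell by a cocycle of bounded range in $T\cup T'$. Such a cocycle is the sum of $\delta t$ over the cells $t'$ that it contains, so it is a product of nearby $X$-checks in $T$.

Thus each new check is a product of boundedly many nearby conjugated old checks, and conversely. The standard family therefore has the required property. Finally, $U$ fixes $\bar Z$ and maps $\bar X$ to an $X$-type logical operator, so it acts as the logical identity.

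\emph{(ii)} Use the standard family, and let $U$ be $\bar X$, the Hadamard gate on all cells of degree $0$, or the sitewise swap of the two blocks.

\emph{(iii)} Shift the relative coordinates of each block by $1$, and view the points of $[0,2L+2]^6$ as the cells of the cube complex $[0,L+1]^6$. The complex of block $j$ becomes the complex of cochains that vanish on the boundary faces normal to the directions $2j-1$ and $2j$. Its qubits sit on the $2$-cells.

We use the cup product. On an interval with vertices $o_k$ and edges $e_k$ from $o_k$ to $o_{k+1}$, the non-zero products are $o_ko_k=o_k$ and $o_ke_k=e_ko_{k+1}=e_k$. On the cube we take the tensor product. This product is associative and satisfies the Leibniz rule. For cochains $w_1,w_2,w_3$ of the three blocks, let $\Phi(w_1,w_2,w_3)$ be the sum of the coefficients of the $6$-cells in $w_1w_2w_3$. The product vanishes on the whole boundary, so
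\begin{equation}\label{eq:stokes}
\Phi(\delta w_1,w_2,w_3)+\Phi(w_1,\delta w_2,w_3)+\Phi(w_1,w_2,\delta w_3)=0 .
\end{equation}
The diagonal unitary $U=(-1)^\Phi$ is a circuit of CCZ gates of bounded depth and range. By \eqref{eq:stokes}, the value of $\Phi$ on cocycles depends only on their classes. The product of the supports of the three operators $\bar X$ is a single $6$-cell. So $U$ is the logical CCZ gate.

The unitary $U$ commutes with all $Z$-type checks. It multiplies the $X$-check at a cell $y$ of the first block by $(-1)^{\Phi(\delta y,w_2,w_3)}$, and similarly for the other blocks. Let $\Pi_y$ be the projection on which all $Z$-checks of the three shapes within distance $3$ of $y$ are satisfied. By \eqref{eq:stokes}, the extra factor is $1$ on its range. In the standard family, replace $(1-S)/2$, for each $X$-check $S$ at a cell $y$ of these blocks, by $1-\Pi_y(1+S)/2$. The resulting family is admissible and invariant under $U$. \qed

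\section{Fillings: Proof of Lemma~\ref{lem:geometry}}\label{app:fill}

We treat the blocks, and the $X$- and $Z$-parts, one after another. An idle check is flipped by $X$ on its qubit, and $Z$ on an idle qubit is a check. So we may ignore idle qubits.

\emph{Pushing.} Consider $X$-type operators, and hence the map $\delta$, on a box. Ignore directions with interval $\{0\}$. Call a coordinate an \emph{edge value} if it is even in an absolute direction or odd in a relative direction, and a \emph{vertex value} otherwise. Then $\delta$ is the cubical boundary operator, with faces outside the box omitted. If there are $k$ absolute directions, a cell $x$ has $k-\deg x$ edge values.

Let $y$ be a non-zero cycle, $\delta y=0$, and let $h$ be its highest layer in direction $i$. Then $h$ is a vertex value, unless it is an edge value at the upper end of the box. Suppose it is a vertex value and $y$ also occupies a lower layer. Let $y'$ be the layer $h$ of $y$, translated to $h-1$. By the condition $\delta y=0$ in layer $h$, adding $\delta y'$ to $y$ deletes layer $h-1$ and moves layer $h$ to $h-2$, or deletes it too if $h-2$ is outside the box. We call this a \emph{push}. Repeated pushes \emph{flatten} $y$ into a single vertex layer, or annihilate it. The same can be done upwards. So $y$ can be flattened in direction $i$ unless it occupies edge values at both ends of the box. Pushes stay inside the bounding box of $y$, do not increase $|y|$, and preserve flatness in the other directions.

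\emph{Code boxes and pinned boxes.} Let $y$ have degree $0$ or $1$ and diameter at most $L$. It can be flattened in every relative direction, since these end in vertex values. It can also be flattened in two absolute directions, since these have length at least $2L$ or a vertex value at one end. The cells of the result have at most $k-2$ edge values, so the result is $0$.

In degree $0$, the pushes write $y$ as a sum of $X$-checks in its bounding box, which proves (LI). In degree $1$, let $y$ be the relevant part of $\gamma$, and flip the qubits of each $y'$ one at a time. There are $O(1+\diam\gamma)$ pushes of at most $|\gamma|$ flips each. Between pushes, the current cycle lies in $\pi(\gamma)$, where $\pi$ truncates each coordinate to an interval. The map $\pi$ does not increase distances, so $\pi(\gamma)$ is connected. During a push, the cycle and the flipped qubits stay within distance $2$ of $\pi(\gamma)$. Joining this neighbourhood to $\gamma$ by a path gives the connected set required in (F).

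For $Z$-type operators we use $\delta^{\mathsf T}$, for which edge and vertex values are exchanged. Each absolute direction has a vertex value at its upper end, and two relative directions have length at least $2L$. So the same argument applies.

\emph{Pierced boxes, $X$-type.} Push downwards in directions $3$ and $4$. The hole is closed under these pushes, so they work as before, and cells that land in the hole are deleted. The flattened cycle lies in a slice with fixed even $x_3,x_4$. This slice is a box, and the previous argument completes the proof.

\emph{Pierced boxes, $Z$-type.} Let $\delta^{\mathsf T}y=0$, where $y$ has degree $0$ or $-1$ and diameter $D\le L$. If $y$ has no cell with $x_1=-1$, it is a cycle of the standard box, and we are done. Otherwise flatten it in direction $2$, and push it down in direction $1$ until it lies in the layers $x_1\in\{-1,0\}$.

Choose a rectangle $B_3\times B_4$ with sides $O(D+1)$ that contains the projection of $y$ to directions $3,4$, such that each end of each $B_i$ is odd or is an end of $[0,2L]$. Put $B_i'=B_i\cap[0,2\ell_i]$. If both $B_i'$ are non-empty and one of them is all of $[0,2\ell_i]$, enlarge the rectangle so that both are. Since $|\ell_3-\ell_4|\le1$, its sides remain $O(D+1)$.

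The cells of the shape in $\{-1,0\}\times\{x_2\}\times B_3\times B_4$ form a subcomplex $\mathsf S$ for $\delta^{\mathsf T}$ that contains $y$. With the cells of the hole added it would be acyclic. By the long exact sequence, $\mathsf S$ has the homology of $B_3'\times B_4'$. An interval $B_i'$ has homology in degree $0$ if it equals $[0,2\ell_i]$, in degree $-1$ if both its ends are odd, and none otherwise. By our choice, $\mathsf S$ has no homology in degree $-1$. It has homology in degree $0$ only if the rectangle contains $[0,2\ell_3]\times[0,2\ell_4]$.

In degree $0$, therefore, $y$ is a sum of nearby $Z$-checks unless it is within distance $O(D+1)$ of the seam. In every case the operator is a product of checks and possibly $\bar Z$, so it is a scalar on $\cC_\pm$. This proves (LI). In degree $-1$, the cycle $y$ is the boundary of a set of $O((D+1)^2)$ qubits in $\mathsf S$. Flip them in order of increasing $x_3$. At every moment, the remaining syndrome lies in $y$ or within distance $2$ of the current row, which has length $O(D+1)$. Since $D\le R|\gamma|$, this proves (F). \qed

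\end{document}
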